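# Finite boundary regularity of proper holomorphic maps into balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smoothly bounded strictly pseudoconvex domain in $\mathbb C^n$ admits a proper holomorphic embedding, $C^k$ up to the boundary, into a ball of dimension at most $C_nk^n$. For the ball, the embedding can be chosen non-rational. Hence no finite boundary regularity forces proper maps between balls to be rational in all codimensions. Conversely, a proper holomorphic map $\mathbb B^n\to\mathbb B^N$ of class $C^s$ is rational if $s>k/2$ and $N\le\binom{n-1+k}{k}$.

## 1. Introduction

Throughout, $n\ge2$, and regularity is meant up to the boundary. We consider two questions.

1. Does every smoothly bounded strictly pseudoconvex domain admit a proper holomorphic embedding of class $C^1$, or $C^k$, into a finite-dimensional ball?
2. Is there a finite $t$, independent of $N$, such that every proper holomorphic map $\mathbb B^n\to\mathbb B^N$ of class $C^t$ is rational?

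### Previous results

Forstnerič [F1] and Løw [Lø] embedded strictly pseudoconvex domains into balls, and Løw's embeddings are continuous up to the boundary. In general $C^\infty$ embeddings do not exist [F1]. Lempert [Le] embedded domains with real-analytic boundary into the ball of $\ell^2$. Dor [Do] found continuous non-rational proper maps $\mathbb B^n\to\mathbb B^{n+1}$. To my knowledge, the most regular non-rational examples are those of Stensønes [Ss], which are $C^\alpha$ with $\alpha<1/6$.

The basic rigidity result, which we will use, is the following.

**Theorem F** (Forstnerič [F2, Theorem 1.4]). *Let $N>n$, and let $U$ be an open ball centred on $\partial\mathbb B^n$. If $F:\overline{\mathbb B^n}\cap U\to\mathbb C^N$ is of class $C^{N-n+1}$, is holomorphic in $\mathbb B^n\cap U$, and satisfies $|F|=1$ on $\partial\mathbb B^n\cap U$, then $F$ is rational.*

Question 2 is suggested by the low-codimension results. Huang [Hu] showed that $C^2$ suffices if $N\le2n-2$, and Huang–Ji–Xu [HJX] showed that $C^3$ suffices if $N\le n(n+1)/2$. For maps with a Zariski dense group of symmetries, $C^\alpha$ with $\alpha>1/2$ suffices [H+]. The gap between $1/6$ and $N-n+1$ is pointed out in [Mi]; see also [GL].

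### New results

**Theorem A.** *There is a constant $C_n$, depending only on $n$, with the following property. Let $\Omega\subset\mathbb C^n$ be a bounded strictly pseudoconvex domain with $C^\infty$ boundary, let $k\ge1$ be an integer, and let $f$ be a holomorphic map from a neighbourhood of $\overline\Omega$ to some $\mathbb C^\nu$. For every sufficiently small $\eta>0$ there is a map $F\in C^k(\overline\Omega,\mathbb C^N)$, holomorphic in $\Omega$, with $N\le C_nk^n$ and*
$$\eta^2|f|^2+|F|^2=1\quad\text{on }\partial\Omega .$$

With $f(z)=z$, the map $(\eta f,F)$ is a proper holomorphic embedding of class $C^k$ into a ball. So the answer to Question 1 is **yes**. With $\Omega=\mathbb B^n$ and $f(z)=(z,e^{z_1})$, the embedding is not rational. So the answer to Question 2 is **no**. By Theorem F, this last map is not $C^\infty$ near any boundary point.

**Theorem B.** *Let $k\ge1$ be an integer, $N\le\binom{n-1+k}{k}$, and $s>k/2$. Then Theorem F holds with $C^s$ in place of $C^{N-n+1}$.*

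One can always take $k\le N-n+1$, so the threshold is at most half of Forstnerič's. For $n\ge3$ it is sublinear in $N$. Taking $k=2$ shows that $C^{1+\varepsilon}$ suffices when $N\le n(n+1)/2$. Since rational proper maps are holomorphic across the sphere [CS], the hypotheses $C^2$ in [Hu] and $C^3$ in [HJX] both drop to $C^{1+\varepsilon}$.

Let $s(n,N)$ be the infimum of those $s$ for which all proper holomorphic maps $\mathbb B^n\to\mathbb B^N$ of class $C^s$ are rational. For $N>n$, the two theorems give
$$c_nN^{1/n}-1\le s(n,N)\le\tfrac12\big((n-1)!\,N\big)^{1/(n-1)} .$$
I do not determine the exact order of growth.

### Method

Both proofs use the mechanism behind Stein's tangential Lipschitz gain [St], in the form given by Ravisankar [Ra]. At depth $\delta$ the domain contains a polydisc of normal radius about $\delta$ and tangential radius about $\sqrt\delta$. One estimates mixed derivatives on this polydisc by Cauchy's formula and then integrates in the normal direction.

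For Theorem B we iterate this argument. For Theorem A we use the same polydisc estimates to show that everything built at earlier scales lies locally very close to a subspace of bounded dimension.

Adding peak functions in orthogonal directions is an idea from [F1, Lø, Ss], and the iteration is in the spirit of Nash's. The positivity step is related to [CD]. The new point is that each stage can be made accurate to high order in a fixed target dimension.

## 2. Geometry near the boundary

In Sections 2 and 3, the constants $c,C$, and those implicit in $\lesssim$ and $\approx$, **depend only on $n$**. There are two parameters, an integer $m\ge n+2$ and a number $K\ge2$. The symbols $O(\cdot)$ and $o(1)$, as $\delta\to0$, and the phrase "$\delta$ small" may depend on $\Omega,m,K$. They are uniform in everything else, including the stage of the iteration.

Let $M=\partial\Omega$, and let $r$ be a smooth strictly plurisubharmonic defining function near $\overline\Omega$. For $q\in M$, let $H_q(v,w)=\sum r_{j\bar l}(q)v_j\bar w_l$, $H_q(v)=H_q(v,v)$, and
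$$\lambda_q(z)=-2\sum r_j(q)(z-q)_j-\sum r_{jl}(q)(z-q)_j(z-q)_l .$$
For $p,q\in M$, Taylor's formula gives
$$r(z)=-\operatorname{Re}\lambda_q(z)+H_q(z-q)+O(|z-q|^3),\tag{1}$$
$$\lambda_p(z)=\lambda_q(z)+\overline{\lambda_q(p)}-2H_q(z-q,p-q)+O\big((|z-q|+|p-q|)^3\big).\tag{2}$$
To get (2), replace $r$ by its quadratic Taylor polynomial at $q$ in the expression $\lambda_p(z)-2r(p)$.

We recall the standard globalization of $\lambda_q$. Let $\chi_q(z)=\chi(z-q)$, where $\chi\ge0$ is a cutoff with small support, equal to $1$ near $0$. By (1), the closed forms $\bar\partial\chi_q/\lambda_q$ are smooth and uniformly bounded on a pseudoconvex neighbourhood of $\overline\Omega$. Let $v_q$ be Hörmander's $L^2$-minimal solution of $\bar\partial v_q=\bar\partial\chi_q/\lambda_q$. On a smaller neighbourhood, $v_q$ depends continuously on $q$, and $|v_q|\le A$ for some $A=A(\Omega)$. Put
$$\ell_q=(\chi_q/\lambda_q-v_q+A+1)^{-1}.$$
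Near $q$ this equals $\lambda_q/(1+(A+1-v_q)\lambda_q)$. Away from $q$, and near $\overline\Omega$, the bracket has real part at least $1$. Therefore:

* the $\ell_q$ are holomorphic and uniformly bounded on a fixed neighbourhood of $\overline\Omega$;
* $\ell_q=\lambda_q+O(|\lambda_q|^2)$ near $q$;
* for each $t>0$, $\operatorname{Re}\ell_q$ has a positive lower bound on $\overline\Omega\setminus B(q,t)$, uniformly in $q$.

Let $A_q$ be the $H_q$-orthogonal projection onto the complex tangent space at $q$, followed by an isometry from that space, with the form $H_q$, onto $\mathbb C^{n-1}$. Define
$$\zeta_q=\zeta_{q,\delta}=(\zeta_q',\zeta_q^n)=\big(\delta^{-1/2}A_q(z-q),\ \delta^{-1}\ell_q(z)\big),$$
$$W_q=|1+\zeta_q^n|,\qquad \Omega_\delta=\{r<\delta/4\}.$$
The map $\zeta_q$ is a holomorphic coordinate system on a ball of fixed radius about $q$. Also $W_q\ge1$ on $M$.

**Lemma 1.** *There is $t_0=t_0(\Omega)>0$ such that the following hold for small $\delta$, for $p,q\in M$, and for $z\in\Omega_\delta$.*

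(a) *$W_q(z)\approx1+|\zeta_q(z)|$ and $|z-q|^2=O(\delta W_q(z))$. If $|z-q|\le t_0$, then $|\zeta_q'(z)|^2\lesssim W_q(z)$.*

(b) *If $z,p,q$ have mutual distances at most $t_0$, then each of $W_p(z),W_q(z),W_q(p)$ is $\lesssim$ the sum of the other two.*

(c) *If $|\zeta_p(z)|\le1$, then $W_q(z)\approx W_q(p)$. If $|\zeta_q(p)|\le1$, then $W_q(z)=O(W_p(z))$.*

(d) *In the coordinates $\zeta=\zeta_q$ we have $r/\delta=-\operatorname{Re}\zeta^n+|\zeta'|^2+o(1)$, in $C^\infty$ on bounded sets. In particular, the coordinate ball $\mathcal B_q=\{|\zeta_q|\le1/8\}$ lies in $\Omega_\delta$. When $\zeta$ and $y=\zeta_q(p)$ stay bounded, $\zeta_p=\Lambda_{pq}(\zeta)+o(1)$, where*
$$\Lambda_{pq}(\zeta)=\big(U_{pq}(\zeta'-y'),\ \zeta^n+\overline{y^n}-2\zeta'\cdot\overline{y'}\big)$$
*and $U_{pq}$ is unitary.*

*Proof.* If $t_0$ is small and $|z-q|\le t_0$, then
$$\operatorname{Re}(\delta+\lambda_q)\ge\tfrac34\delta+\tfrac12H_q(z-q),\qquad|\ell_q-\lambda_q|\le|\lambda_q|/10 .$$
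Hence
$$\delta W_q(z)\approx\delta+|\lambda_q(z)|\gtrsim H_q(z-q)\ge\delta|\zeta_q'(z)|^2.\tag{3}$$
Away from $q$, $W_q$ is of exact order $\delta^{-1}$, while $\zeta_q'=O(\delta^{-1/2})$. This proves (a).

By (2), the quantity $|\lambda_p(z)-\lambda_q(z)-\overline{\lambda_q(p)}|$ is $\lesssim$ the sum of any two of $H_q(z-q)$, $H_q(p-q)$, $H_p(z-p)$. With (3), this proves (b).

In (c), the case of three nearby points follows from (b). Otherwise the two quantities being compared are of exact order $\delta^{-1}$, and in the first assertion they differ by $O(\delta^{-1/2})$.

Part (d) follows by rescaling (1) and (2). Indeed, when $\zeta$ is bounded, $z-q$ is $O(\sqrt\delta)$ and its normal component is $O(\delta)$. Moreover $A_p=U_{pq}A_q+o(1)$ for a suitable unitary $U_{pq}$, because $A_p^*A_p$ is continuous in $p$. ∎

For $b\ge n+1$ put
$$c_b=\int_{\mathbb C^{n-1}\times\mathbb R}\big((1+|x'|^2)^2+t^2\big)^{-b}\,dx'\,dt,\qquad\text{so that}\quad C^{-b}\le c_b\le C .$$
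By Lemma 1(a), the map
$$u_q=(1,\zeta_q')/(1+\zeta_q^n)\in\mathbb C^n$$
satisfies $|u_q|\le C_*$ on $\Omega_\delta$, where $C_*=C_*(n)\ge1$. Fix $\kappa=1/(12C_*)$.

**Lemma 2.** *For small $\delta$ there are finite sets $\mathcal N,\mathcal P\subset M$ and weights $\mu_p>0$, $p\in\mathcal P$, with these properties.*

(a) *For each $p\in M$ there is $q\in\mathcal N$ with $|\zeta_q(p)|<\kappa$.*

(b) *For $z\in\Omega_\delta$ and $R\ge1$, at most $CR^n$ points $q\in\mathcal N$ satisfy $|z-q|\le t_0/4$ and $W_q(z)\le R$. Moreover, $\sum_{q\in\mathcal N}W_q^{-n-1}\le C$ on $\Omega_\delta$.*

(c) *For integers $n+1\le b\le4m$, we have $\sum_{p\in\mathcal P}\mu_pW_p^{-2b}=c_b+o(1)$ on $M$.*

*Proof.* Use $x=(\zeta_q',\operatorname{Im}\zeta_q^n)$ as coordinates on $M$ near $q$. There is a smooth positive measure $\mu$ on $M$, independent of $\delta$, such that $\delta^{-n}d\mu=dx$ at the centre $q$ of each chart. After decreasing $t_0$, we have $\delta^{-n}d\mu\approx dx$ on $M\cap B(q,t_0)$.

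Choose the points of $\mathcal N$ successively, each outside the sets $\{|\zeta_q|<\kappa\}$ belonging to the earlier ones. By Lemma 1(b),(d), the sets $M\cap\{|\zeta_q|<c\kappa\}$ are disjoint. Each has measure $\approx\delta^n$. So the process stops after $O(\delta^{-n})$ steps, and (a) holds.

Let $q_0$ be one of the points counted in (b). By Lemma 1(b), the disjoint sets belonging to all these points lie in $M\cap B(q_0,t_0)\cap\{W_{q_0}\le CR\}$. This set has measure $\lesssim\delta^nR^n$ by Lemma 1(a), which proves the count. Summing dyadically bounds the part of $\sum W_q^{-n-1}$ with $|z-q|\le t_0/4$. The remaining part is $O(\delta^{-n}\delta^{n+1})$.

For $z\in M$, Lemma 1(d) gives $W_p(z)=W_z(p)+o(1)$ where $\zeta_z(p)$ is bounded. Lemma 1(b) gives $W_p(z)\gtrsim W_z(p)$ for $|p-z|\le t_0$. Dominated convergence in the chart at $z$ now yields
$$\delta^{-n}\int_MW_p(z)^{-2b}\,d\mu(p)=c_b+o(1),$$
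the distant points contributing $O(\delta^{2b-n})$. The integrand is continuous in $(p,z)$, so a sufficiently fine Riemann sum gives (c). ∎

For a polynomial $P(\zeta,\bar\zeta)$, let $\|P\|$ be the sum of the moduli of its coefficients. For a real function $e$ on $M$, let $[e]_\delta$ be the infimum of all $\varepsilon$ with the following property: for each $p\in M$ there is a real-valued polynomial $P_p$ of degree $<m$ such that
$$\|P_p\|\le\varepsilon,\qquad|e-P_p(\zeta_{p,\delta})|\le\varepsilon|\zeta_{p,\delta}|^m\quad\text{on }M .$$
Then $\sup|e|\le[e]_\delta$, and $[e]_\delta<\infty$ if $e$ is smooth. The next lemma lets us control this norm by sup norms.

**Lemma 3.** *There is $\theta=\theta(n)\in(0,1)$ with the following property. Let $h=\tilde h(\zeta_p,\bar\zeta_p)$ be real, where $\tilde h(\zeta,\xi)$ is holomorphic and bounded by $1$ for $|\zeta|,|\xi|<1/8$. Suppose $|h|\le\epsilon$ on $M\cap\{|\zeta_p|<1/8\}$. Then there is a real-valued polynomial $P$ of degree $<m$ such that*
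$$\|P\|\le C^m\epsilon^\theta+o(1),\qquad|h-P(\zeta_p)|\le(C^m\epsilon^\theta+o(1))|\zeta_p|^m\quad\text{on }M\cap\{|\zeta_p|\le c\}.$$

*Proof.* Parametrize $M$ and the quadric $\operatorname{Re}\zeta^n=|\zeta'|^2$ by $x=(\zeta',\operatorname{Im}\zeta^n)\in\mathbb R^{2n-1}$. Let $h_1(x)$ and $h_0(x)$ be the respective restrictions of $h$. By Lemma 1(d) and Cauchy's estimates for $\tilde h$, we have $h_1-h_0=o(1)$ in $C^m$ on a cube $[-t_1,t_1]^{2n-1}$, where $t_1=t_1(n)$ is small.

The function $h_0$ extends holomorphically, with bound $1$, to the polydisc of radius $t_1$. On the real cube it is bounded by $\epsilon+o(1)$. The two-constants theorem, applied in each variable in turn, bounds it by $(\epsilon+o(1))^\theta$ on the polydisc of radius $t_1/2$. Hence
$$|\partial^\alpha h_1|/\alpha!\le C^m\epsilon^\theta+o(1)\qquad(|\alpha|\le m)$$
on $[-t_1/4,t_1/4]^{2n-1}$. Take for $P$ the Taylor polynomial of $h_1$ at $0$. ∎

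## 3. Proof of Theorem A

Put $\tau=K^{-\theta m/4}$ and $\delta_j=K^{-2j}\delta_0$. We will determine constants $C_0,C_1,C_2\ge1$ depending only on $n$. Then we choose $K=K(n)$ large, in particular so that $\tau^2\le1/2$. Finally we choose $\delta_0$ small.

We construct holomorphic maps $G_j:\Omega_{\delta_j}\to\mathbb C^N$, $j\ge1$, with $N$ given by (9) below. Setting $F_j=\sum_{i=1}^j\tau^{i-1}G_i$, we require
$$|G_j|\le C_1^m\ \text{ on }\Omega_{\delta_j},\qquad 1-\eta^2|f|^2-|F_j|^2=\tau^{2j}(1+e_j)\ \text{ on }M,\qquad[e_j]_{\delta_j}<C_0^{-m}.\tag{4}$$
We start with $F_0=0$ and $e_0=-\eta^2|f|^2$. The last condition holds for $j=0$ when $\eta$ is small.

Suppose $G_1,\dots,G_j$ have been constructed. Write $\delta=\delta_{j+1}$, $e=e_j$, and $\zeta_p=\zeta_{p,\delta}$. Since $\zeta_{p,\delta_j}=(K^{-1}\zeta_p',K^{-2}\zeta_p^n)$, there are real-valued polynomials $P_p$ of degree $<m$ with
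$$\|P_p\|\le C_0^{-m},\qquad|e-P_p(\zeta_p)|\le K^{-m}|\zeta_p|^m\quad\text{on }M.\tag{5}$$
We use the following observation twice.

$(*)$ *A quantity on $M$ that is $O(W_q^a)$, and is $o(1)$ wherever $\zeta_q$ is bounded, is $o(1)\,W_q^{a+1}$.*

### Step 1. The defect is nearly a sum of squares

Consider
$$Q_p(\zeta)=\frac{1-\tau^2}{c_{3m}}\big(1+2|\zeta'|^2+|\zeta^n|^2\big)^m+\frac{P_p(\zeta)}{c_{4m}}$$
as a Hermitian form in the monomials $\zeta^\alpha$, $|\alpha|\le m$. The first term is diagonal, with entries between $c$ and $C^m$. The second has operator norm at most $C^mC_0^{-m}$. Fix $C_0$ so large that the form is positive. Then $Q_p=|R_p|^2$, where $R_p$ is a vector of holomorphic polynomials of degree $\le m$ with $|R_p(\zeta)|\le C^m(1+|\zeta|)^m$.

Put $\varphi_p=R_p(\zeta_p)(1+\zeta_p^n)^{-4m}$. On the quadric $\operatorname{Re}\zeta^n=|\zeta'|^2$ we have the identity
$$1+2|\zeta'|^2+|\zeta^n|^2=|1+\zeta^n|^2 .$$
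By Lemma 1(d) and $(*)$, it follows that on $M$
$$\big(1+2|\zeta_p'|^2+|\zeta_p^n|^2\big)^m=W_p^{2m}+o(1)W_p^{2m+1}.$$
Combining this with (5) gives
$$\Big||\varphi_p|^2-\frac{1-\tau^2}{c_{3m}}W_p^{-6m}-\frac{e}{c_{4m}}W_p^{-8m}\Big|\le(C^mK^{-m}+o(1))W_p^{-2n-2}.$$
Summing with Lemma 2(c), we obtain
$$\Big|\sum_{p\in\mathcal P}\mu_p|\varphi_p|^2-(1-\tau^2+e)\Big|\le C^mK^{-m}+o(1)\quad\text{on }M.\tag{6}$$

### Step 2. Reducing the number of squares

Assign to each $p\in\mathcal P$ a point $q=q(p)\in\mathcal N$ with $|\zeta_q(p)|<\kappa$. Lemma 2(c), with $b=n+1$ and evaluated at $q$, gives $\sum_{q(p)=q}\mu_p\le C$.

Write $\zeta=\zeta_q$, $u=u_q$, and $\Lambda=\Lambda_{pq}$. Every affine function of $\zeta$, divided by $1+\zeta^n$, is an affine function of $u$. Therefore
$$R_p(\Lambda(\zeta))=(1+\zeta^n)^mS_p(u),\qquad1+\Lambda^n(\zeta)=(1+\zeta^n)(1+\omega_p(u)),$$
where $S_p$ is a polynomial map of degree $\le m$ and $\omega_p$ is linear. On $\Omega_\delta$ we have $|S_p(u)|\le C^m$ and $|\omega_p(u)|\le3\kappa C_*=1/4$.

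Let $J=\lceil m\log_2K\rceil$, and define
$$\psi_p=(1+\zeta^n)^{-3m}S_p(u)\sum_{l=0}^J\binom{-4m}{l}\omega_p(u)^l .$$
Since $|\binom{-4m}{l}|\le2^{4m+l}$, we have $|\psi_p|\le C^mW_q^{-3m}$ on $\Omega_\delta$, with $C$ independent of $J$.

The full binomial series would give $R_p(\Lambda(\zeta))(1+\Lambda^n(\zeta))^{-4m}$. This function differs from $\psi_p$ by at most $C^m2^{-J}W_q^{-3m}$. By Lemma 1(c),(d) and $(*)$, it differs from $\varphi_p$ on $M$ by $o(1)W_q^{1-3m}$. Thus
$$|\psi_p-\varphi_p|\le(C^mK^{-m}+o(1))W_q^{1-3m}\quad\text{on }M .$$

Let $\Psi_q$ be the direct sum of the maps $\sqrt{\mu_p}\,\psi_p$ with $q(p)=q$. Using (6) and Lemma 2(b), we get
$$|\Psi_q|\le C^mW_q^{-3m}\quad\text{on }\Omega_\delta,\tag{7}$$
$$\Big|\sum_{q\in\mathcal N}|\Psi_q|^2-(1-\tau^2+e)\Big|\le C^mK^{-m}+o(1)\quad\text{on }M.\tag{8}$$
The map $\Psi_q$ is a scalar function times a polynomial map of degree $\le m+J$ in $u_q\in\mathbb C^n$. So it takes values in a subspace $V_q$ of dimension at most $\binom{m+J+n}{n}$.

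### Step 3. Choosing orthogonal directions

Call distinct points $q,q'\in\mathcal N$ *neighbours* if $W_q(z)\le K$ and $W_{q'}(z)\le K$ for some $z\in M$. In that case $|q-q'|=O(\sqrt\delta)$ and $W_{q'}(q)\lesssim K$. By Lemma 2(b), each point has fewer than $\lceil CK^n\rceil$ neighbours. Put
$$N=\binom{m-1+n}{n}+\lceil CK^n\rceil\binom{m+J+n}{n}.\tag{9}$$
This number is independent of $j$. We can successively choose linear isometries $I_q:V_q\to\mathbb C^N$ so that the range of $I_q$ is orthogonal to

* the Taylor coefficients of order $<m$ of $F_j$ at $q$, in the coordinates $\zeta_q$, and
* the ranges already chosen for the neighbours of $q$.

Set $G=G_{j+1}=\sum_qI_q\Psi_q$. By (7) and Lemma 2(b), $|G|\le C_1^m$ on $\Omega_\delta$. This fixes $C_1$; the bounds on the earlier $G_i$ have not been used so far.

If distinct $q,q'$ are not neighbours, then $W_qW_{q'}\ge K$ on $M$. Hence $|\Psi_q||\Psi_{q'}|\le C^mK^{-m}(W_qW_{q'})^{-n-1}$ there. Summing and using (8) gives
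$$\big||G|^2-(1-\tau^2+e)\big|\le C^mK^{-m}+o(1)\quad\text{on }M.\tag{10}$$

### Step 4. Interaction with the earlier stages

For $i\le j$, let $\hat G_i$ be the Taylor polynomial of $G_i$ at $q$ of degree $<m$ in $\zeta_q$. As a function, it does not depend on the scale of the coordinates.

The ball $|\zeta_{q,\delta_i}|\le1/8$ lies in $\Omega_{\delta_i}$. By Cauchy's estimate, the homogeneous term of degree $l$ of $G_i$ is at most $C_1^m(8|\zeta_{q,\delta_i}|)^l$. Therefore
$$|G_i-\hat G_i|\le C^m|\zeta_{q,\delta_i}|^m\le C^mK^{-m(j+1-i)}W_q^m\quad\text{on }\Omega_\delta .$$
For the first inequality, sum the tail of the series where $|\zeta_{q,\delta_i}|\le1/16$, and bound $G_i$ and $\hat G_i$ separately elsewhere.

The range of $I_q$ is orthogonal to all values of $\sum_i\tau^{i-1}\hat G_i$. So for $z,w\in\Omega_\delta$,
$$|\langle I_q\Psi_q(z),\tau^{-j}F_j(w)\rangle|\le C^mW_q(z)^{-3m}W_q(w)^m\sum_{l\ge1}(\tau^{-1}K^{-m})^l .$$
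Here $\tau^{-1}K^{-m}\le K^{-3m/4}\le1/2$. If $z,w\in\mathcal B_p$, then $W_q(z)\approx W_q(w)$ by Lemma 1(c). Summing over $q$, we obtain
$$|\langle G(z),\tau^{-j}F_j(w)\rangle|\le C^mK^{-3m/4}\qquad(z,w\in\mathcal B_p,\ p\in M).\tag{11}$$

### Step 5. The new error

By the definition of $e_{j+1}$ in (4),
$$E:=\tau^2e_{j+1}=1-\tau^2+e-|G|^2-2\operatorname{Re}\langle G,\tau^{-j}F_j\rangle .$$
By (10) and (11), $\sup_M|E|\le C^mK^{-3m/4}+o(1)$.

Fix $p\in M$ and write $E=(e-P_p(\zeta_p))+h$, where
$$h=1-\tau^2+P_p(\zeta_p)-|G|^2-2\operatorname{Re}\langle G,\tau^{-j}F_j\rangle .$$
By (11) and the bound on $G$, the polarization $\tilde h$ is bounded by $C^m$ for $|\zeta|,|\xi|<1/8$. By (5), $|h|\le C^mK^{-3m/4}+o(1)$ on $M\cap\mathcal B_p$.

Apply Lemma 3 to $C^{-m}h$, and use (5) again. This gives a real-valued polynomial $P$ of degree $<m$ such that $\|P\|$ and $|E-P(\zeta_p)|/|\zeta_p|^m$ are at most $C^mK^{-3\theta m/4}+o(1)$, the latter on $M\cap\{0<|\zeta_p|\le c\}$. On the rest of $M$ the same bound, with a larger $C$, follows by estimating $E$ and $P$ separately. Dividing by $\tau^2=K^{-\theta m/2}$, we find
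$$[e_{j+1}]_{\delta_{j+1}}\le(C_2K^{-\theta/4})^m+o(1).$$

Choose $K$ with $K^{\theta/4}\ge2C_0C_2$. The $o(1)$ terms depend on the data of the stage only through the fixed bounds in (4) and (5), so they are uniform in $j$. Hence, for $\delta_0$ small, $[e_{j+1}]_{\delta_{j+1}}<C_0^{-m}$ at every stage. This completes the induction.

### Convergence

The set $\Omega_\delta$ contains a neighbourhood of $\overline\Omega$ of width proportional to $\delta$. Cauchy's estimates give
$$\|\tau^{j-1}G_j\|_{C^k(\overline\Omega)}\le\text{const}\cdot K^{j(2k-\theta m/4)},$$
with a constant independent of $j$. Take $m=\lceil9k/\theta\rceil+n+2$. Then $F_j$ converges in $C^k(\overline\Omega)$ to a map $F$ that is holomorphic in $\Omega$. By (4), $\eta^2|f|^2+|F|^2=1$ on $M$. Since $K$ and $\theta$ depend only on $n$, (9) gives $N\le C_nk^n$. ∎

## 4. Proof of Theorem B

By Theorem F, it suffices to show that $F$ is $C^\infty$ near one boundary point.

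After a Cayley transform, the source is a box
$$D=\{(z,w):\ |z-z_0|<\varepsilon,\ |\operatorname{Re}w-x_0|<\varepsilon,\ 0<\rho<\varepsilon\},\qquad\rho=\operatorname{Im}w-|z|^2,$$
where $z\in\mathbb C^{n-1}$ and $\varepsilon<1$. Let $\Sigma$ be its face $\rho=0$. In this section, $O(\cdot)$ means locally uniformly on $D\cup\Sigma$.

Put
$$L_j=\partial_{z_j}+2i\bar z_j\partial_w,\qquad T=\partial_w .$$
Give $L_j$ and $\bar L_j$ weight $1$, and give $T$ weight $2$. Write $|X|$ for the weight of a word $X$ in these fields. For $a>0$, let $\Gamma^a$ consist of the smooth functions $g$ on $D$, holomorphic in $w$, such that
$$Xg=O\big(1+\rho^{(a-|X|)/2}\big)\quad\text{for every word }X .$$
If $g\in\Gamma^a$ and $0<\gamma\le\min(a,1)$, then $Tg=O(\rho^{\gamma/2-1})$. So $g$ extends continuously to $\Sigma$, and by the Hardy–Littlewood theorem it is locally uniformly $C^{\gamma/2}$ in $w$.

The first lemma is the argument of [Ra], applied to derivatives of all orders.

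**Lemma 4.** *Let $\sigma>0$ be a non-integer. If $F$ is holomorphic on $D$ and $T^lF=O(\rho^{\sigma/2-l})$ for some integer $l>\sigma/2$, then $F\in\Gamma^\sigma$.*

*Proof.* Heisenberg translations preserve $\rho$ and the vector fields, so we may move a given point to $(0,i\rho)$. There $X$ acts on holomorphic functions as a fixed linear combination of the $\partial_z^\alpha\partial_w^j$ with $|\alpha|+2j=|X|$. Cauchy's estimate on the polydisc with tangential radii $c\sqrt\rho$ and normal radius $c\rho$ gives
$$T^lXF=XT^lF=O\big(\rho^{(\sigma-|X|)/2-l}\big).$$
Now integrate $l$ times in $\operatorname{Im}w$, starting from a fixed height. No logarithms occur, since $\sigma\notin\mathbb Z$. ∎

**Lemma 5.** *Let $g$ be a vector of functions in $\Gamma^a$, let $0<\gamma\le\min(a,1)$, and let $\Phi$ be holomorphic near $g(D\cup\Sigma)$. If $|X|\ge a+\gamma$, then*
$$X(\Phi\circ g)=\Phi'(g)Xg+O\big(\rho^{(a+\gamma-|X|)/2}\big).$$

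*Proof.* The other terms of the chain rule are locally bounded multiples of products $X_1g\cdots X_\nu g$, with $\nu\ge2$, $|X_i|\ge1$, and $\sum|X_i|=|X|$. Such a product is $O(\rho^{(b-|X|)/2})$, where $b=\sum\min(a,|X_i|)$. If all $|X_i|\le a$, then $b=|X|\ge a+\gamma$. Otherwise one summand equals $a$ and another is at least $\gamma$. ∎

The third lemma uses Dyn'kin's device of pseudoanalytic extension.

**Lemma 6.** *Let $f,g$ be holomorphic maps from an upper half-disc centred at $0$ to $\mathbb C^N$, continuous up to the diameter, with $\langle f,g\rangle$ constant on the diameter. Let $a>0$, $0<b<1$, and let $l>a+b$ be an integer. Suppose that $g\in C^b$ and $|f^{(j)}|\le\mathrm{const}\cdot(1+y^{a-j})$ for $j\le l$, where $y=\operatorname{Im}w$. Then near $0$,*
$$|\langle f^{(l)}(w),g(w)\rangle|\le\mathrm{const}\cdot y^{a+b-l},$$
*uniformly in terms of the given bounds.*

*Proof.* Extend $f$ continuously to the lower half-disc by
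$$\tilde f(\xi)=\sum_{j<l}f^{(j)}(\bar\xi)\frac{(\xi-\bar\xi)^j}{j!}.$$
There $\bar\partial\tilde f=f^{(l)}(\bar\xi)(\xi-\bar\xi)^{l-1}/(l-1)!=O(|\operatorname{Im}\xi|^{a-1})$.

Let $\Theta(\xi)=\langle\tilde f(\xi),g(\bar\xi)\rangle$ in the lower half-disc, and let $\Theta$ equal the given constant in the upper half-disc. Then $\Theta$ is continuous, and $\bar\partial\Theta=\langle\bar\partial\tilde f(\xi),g(\bar\xi)\rangle$ below the diameter.

Apply the Cauchy–Pompeiu formula to $\tilde f$ and $\Theta$ on a smaller disc, and differentiate $l$ times at a point $w$ near $0$ with $y>0$. With integrals over the lower half of that disc,
$$f^{(l)}(w)=-\frac{l!}{\pi}\int\frac{\bar\partial\tilde f(\xi)}{(\xi-w)^{l+1}}\,dA+O(1),\qquad0=-\frac{l!}{\pi}\int\frac{\langle\bar\partial\tilde f(\xi),g(\bar\xi)\rangle}{(\xi-w)^{l+1}}\,dA+O(1).$$
Pair the first formula with $g(w)$ and subtract the second. Since $|w-\bar\xi|\le|w-\xi|$, the result is bounded by a constant times
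$$1+\int_{\operatorname{Im}\xi<0}|\operatorname{Im}\xi|^{a-1}|\xi-w|^{b-l-1}\,dA=O(y^{a+b-l}).\qquad∎$$

### The tangential jets

Choose an irrational $\gamma\in(0,1)$ with $k+\gamma<2s$. Cauchy's estimate in $w$ and Lemma 4 give $F\in\Gamma^{k+\gamma}$. Thus $L^\alpha F$ is continuous up to $\Sigma$ for $|\alpha|\le k$.

The $L_j$ are tangent to the level sets of $\rho$, and $L^\alpha|F|^2=\langle L^\alpha F,F\rangle$. Letting $\rho\to0$, in the sense of distributions in $(z,\operatorname{Re}w)$, gives
$$\langle F,F\rangle=1,\qquad\langle F,L^\alpha F\rangle=0\quad(1\le|\alpha|\le k)\qquad\text{on }\Sigma.\tag{12}$$

As is usual in reflection arguments [F2, La], let $E_j=\operatorname{span}\{L^\alpha F:|\alpha|\le j\}$. Pass to a smaller box, possibly with a different centre, so that the dimensions of $E_0,\dots,E_k$ are constant on $\Sigma$. There are two cases.

**Case (i):** $E_k=\mathbb C^N$.

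**Case (ii):** $\dim E_k<N\le\binom{n-1+k}{k}$. Then the vectors $L^\alpha F$, $|\alpha|\le k$, are linearly dependent. Replace $k$ by the least order for which this happens. That order is at least $1$, since $F\neq0$. We still have $F\in\Gamma^{k+\gamma}$, and the bound on $N$ is not needed again.

In both cases, shrink the box and choose a set $\mathcal A$ of multi-indices of length $\le k$ such that the columns of $B=(L^\alpha F)_{\alpha\in\mathcal A}$ form a basis of $E_k$ on $\Sigma$. In case (ii) we include all indices of length $<k$, so there is $\beta\notin\mathcal A$ with $|\beta|=k$.

Permute and split the target coordinates as $v=(v',v'')$ so that the square block $B'$ is invertible on $D\cup\Sigma$, after shrinking once more. Put
$$\Pi v=v''-B''(B')^{-1}v',$$
with $\Pi=0$ in case (i). The kernel of $\Pi$ is the column space of $B$. So $v\mapsto(B^*v,\Pi v)$ is injective at every point of $D\cup\Sigma$, and by continuity
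$$|v|=O(|B^*v|+|\Pi v|).\tag{13}$$

### The bootstrap

We claim that if $\sigma\in\{k+\gamma,k+2\gamma,\dots\}$ and $F\in\Gamma^\sigma$, then $F\in\Gamma^{\sigma+\gamma}$. Fix an integer $l>\sigma+\gamma$.

For fixed $z$, apply Lemma 6 to $f=F(z,\cdot)$ and $g=L^\alpha F(z,\cdot)$, with $a=\sigma/2$ and $b=\gamma/2$. By (12),
$$B^*T^lF=O\big(\rho^{(\sigma+\gamma)/2-l}\big).\tag{14}$$

In case (ii), the function $\Pi L^\beta F$ is holomorphic in $w$, continuous up to $\Sigma$, and zero on $\Sigma$. So it vanishes on $D$. It has the form $\Phi(B,V)$, where $V=L^\beta F$ and $\Phi(B,V)=V''-B''(B')^{-1}V'$. The differential of $\Phi$ is
$$d\Phi=\Pi\big(dV-dB\,(B')^{-1}V'\big).$$
The entries of $B$ and $V$ lie in $\Gamma^{\sigma-k}$. We apply Lemma 5 with $a=\sigma-k$ and the word $X=T^{l-k}\bar L^\beta$, which has weight $2l-k$.

The map $L^\alpha F$ is a polynomial in $\bar z$ with holomorphic coefficients, of degree at most $\alpha_j$ in $\bar z_j$. For $\alpha\in\mathcal A$ we have $|\alpha|\le|\beta|$ and $\alpha\ne\beta$, so $\bar L^\beta L^\alpha F=0$. On the other hand, $\bar L^\beta L^\beta F=\beta!\,(2i)^kT^kF$. Thus $XB=0$ and $XV=\beta!\,(2i)^kT^lF$. Since $\Phi(B,V)\equiv0$, Lemma 5 gives
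$$\Pi T^lF=O\big(\rho^{(\sigma+\gamma)/2-l}\big).\tag{15}$$
In case (i), (15) is trivial.

By (13), (14) and (15), $T^lF=O(\rho^{(\sigma+\gamma)/2-l})$. As $\sigma+\gamma$ is irrational, Lemma 4 proves the claim.

It follows that $XF$ is locally bounded on $D\cup\Sigma$ for every word $X$. Hence so are all derivatives of $F$, and $F$ is $C^\infty$ up to $\Sigma$. By Theorem F, $F$ is rational. ∎
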